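\documentclass[12pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}^2}
\newcommand{\RR}{\mathbb{R}^2}
\newcommand{\ZZ}{\mathbb{Z}^2}
\newcommand{\hT}{\hat{\mathbb{T}}}
\newcommand{\tf}{\tilde{f}}
\newcommand{\hf}{\hat{f}}
\newcommand{\hm}{\hat{m}}
\newcommand{\hx}{\hat{x}}
\newcommand{\hy}{\hat{y}}
\newcommand{\hE}{\hat{E}}
\newcommand{\hY}{\hat{Y}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\length}{length}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{restated}{Theorem 2.1 restated}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Ergodicity of conservative toral endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
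We prove that every non-invertible area preserving $C^{1+\alpha}$ local diffeomorphism of $\TT$ with expanding or hyperbolic linear part is ergodic, and in fact has the K-property. Nothing is assumed about Lyapunov exponents or domination. In the remaining non-invertible homotopy classes, ergodicity is equivalent to transitivity, and the K-property to topological mixing.
\end{abstract}

\maketitle

\section{Introduction}

Ergodicity of volume implies transitivity, and a recurring problem in conservative dynamics is to decide when topological information is enough to go in the other direction. Non-invertible maps of the two-torus are a natural test case. Andersson \cite{And16} proved that an area preserving self-covering of $\TT$ of degree at least two is transitive unless its linear part has an eigenvalue $\pm1$, and left open the question of ergodicity.

Ergodicity has since been obtained under additional hypotheses on the derivative. Andersson, Carrasco and Saghin \cite{ACS} proved it for transitive maps with exponents of opposite signs and large stable manifolds. Lima, Obata and Poletti \cite{LOP} removed the condition on stable manifolds within the open class of non-uniformly hyperbolic maps introduced in \cite{ACS}. Andersson \cite{And26} recently proved stable ergodicity for maps that expand on average over preimages. In the partially hyperbolic setting, Hammerlindl and Tyler \cite{HT} treated essentially accessible maps with constant Jacobian. Gu and Xia \cite{GX} treated maps derived from Anosov which have an invariant splitting, and asked whether the splitting is needed. For partially hyperbolic diffeomorphisms in dimension three there are related results by Gan and Shi \cite{GS} and by Feng \cite{Feng}.

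Here we show that on $\TT$ none of these hypotheses is necessary. In every homotopy class where Andersson's theorem gives transitivity, all conservative $C^{1+\alpha}$ endomorphisms are ergodic and mixing. In particular they are all stably ergodic, and the question of Gu and Xia has an affirmative answer: the splitting can be dropped. In the other non-invertible classes, transitivity still implies ergodicity. This settles, on the torus, the ergodicity part of \cite[Question 3]{ACS}, and does so without non-uniform hyperbolicity.

It was suggested in \cite{ACS} that intersections between different unstable manifolds might lead to ergodicity. Such intersections are also central to the work of Tsujii \cite{Tsu}. We exploit them through an elementary estimate, which shows that typical unstable curves of different ergodic components do not meet. Consequently, if unstable curves do meet, they enclose an open set which belongs to a single component. The idea of trapping large invariant manifolds in this way comes from \cite{RHTU} and \cite{ACS}. The main difficulty is the remaining case, in which one exponent vanishes and the unstable curves are pairwise disjoint. There we use entropy to show that the curves are straight on a large scale, and deduce that the linear part has an eigenvalue $\pm1$.

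The result does not extend to class $C^1$. Quas \cite{Quas} constructed a $C^1$ expanding circle map for which Lebesgue measure is invariant but not ergodic, and its product with the doubling map is a conservative expanding map of $\TT$ which is not ergodic. Nor does the result extend to degree one. A hyperbolic automorphism is homotopic to a conservative diffeomorphism with an invariant disc, and Furstenberg \cite{Fur} found analytic conservative diffeomorphisms of $\TT$ which are minimal but not ergodic.

\section{The result}

Let $m$ denote Lebesgue measure, both on $\RR$ and on $\TT=\RR/\ZZ$. In this paper an \emph{endomorphism} is a local diffeomorphism $f:\TT\to\TT$ of class $C^{1+\alpha}$ for some $\alpha>0$. It is \emph{conservative} if it preserves $m$. Its \emph{linear part} is the integer matrix $A$ by which it acts on $\pi_1(\TT)=\ZZ$, and its \emph{degree} is $d=|\det A|$.

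We call $f$ \emph{transitive} if it has a dense forward orbit, and \emph{topologically mixing} if $f^n(U)\cap U'\neq\emptyset$ for any non-empty open $U,U'$ and all large $n$. Let $\hT$ be the space of full orbits $\hx=(x_n)_{n\in\Z}$, let $\hf$ be the shift, and let $\hm$ be the invariant lift of $m$. The \emph{Pinsker $\sigma$-algebra} $\Pi$ is the largest factor of $(\hf,\hm)$ with zero entropy. We say that $f$ has the \emph{K-property} if $\Pi$ is trivial. This implies that $f$ is ergodic and mixing of all orders.

\begin{theorem}\label{main}
Let $f$ be a conservative endomorphism of degree at least two. If neither $1$ nor $-1$ is an eigenvalue of its linear part, then $f$ has the K-property. In particular, $f$ is ergodic.
\end{theorem}

\begin{theorem}\label{second}
Let $f$ be any conservative endomorphism of degree at least two. Then $f$ is ergodic if and only if it is transitive, and it has the K-property if and only if it is topologically mixing.
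\end{theorem}

When $d\ge2$, an eigenvalue of modulus one is necessarily real, and the linear map $A$ is ergodic exactly when it has no such eigenvalue. So the homotopy classes in Theorem \ref{main} are all those in which its conclusion could hold.

\begin{restated}
Every conservative endomorphism homotopic to an ergodic non-invertible linear map of $\TT$ has the K-property.
\end{restated}

The last step in the proof of Theorem \ref{main} uses its topological predecessor.

\begin{theorem}[Andersson \cite{And16}]\label{andersson}
An area preserving local homeomorphism of $\TT$ of degree at least two, whose linear part has no eigenvalue $\pm1$, is transitive.
\end{theorem}

We close this section with some notation. From now on $f$ is a conservative endomorphism with $d\geq 2$. Its Jacobian $J=|\det Df|$ satisfies $\sum_{f(y)=x}1/J(y)=1$, so $\min J>1$. We write $\pi:\RR\to\TT$ for the projection and $s:\TT\to Q=[0,1)^2$ for its inverse on $Q$. Functions on $\TT$ are also regarded as functions on $\RR$, through $\pi$, and on $\hT$, through $\hx\mapsto x_0$. We fix a lift $\tf$ of $f$, which is a diffeomorphism of $\RR$, and a Lipschitz constant $L\ge\max\{2,\|A\|\}$ for it. The letter $C$ denotes constants that may change from line to line.

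Let $T_k$ be translation by $k\in\ZZ$, and let $G$ be the countable group generated by $\tf$ and these translations. Since $\tf T_k=T_{Ak}\tf$, the set
\[
\Gamma=\{\tf^{-n}T_k\tf^n : n\ge0,\ k\in\ZZ\}
\]
is an increasing union of copies of $\ZZ$. It is therefore an abelian subgroup of $G$, and each of its elements is at bounded distance from the identity. Two points of $\RR$ are in the same $\Gamma$-orbit if and only if their projections have the same image under some $f^n$.

\section{Unstable leaves and entropy}

Let $\chi^-\le\chi^+$ be the Lyapunov exponents of $f$. Their sum is the Birkhoff average of $\log J$, so $\chi^+>0$. For almost every $\hx$, the set
\[
W^u(\hx)=\Big\{\hy:\limsup_{n\to\infty}\tfrac1n\log \operatorname{dist}(x_{-n},y_{-n})<0\Big\}
\]
is a copy of $\R$ if $\chi^-\le0$ and of $\RR$ if $\chi^->0$, and $\hy\mapsto y_0$ is a $C^1$ immersion of it into $\TT$. The lifts of this immersion to $\RR$ are called the \emph{leaves} of $\hx$. They are integer translates of one another, and $\tf$ maps them to leaves of $\hf(\hx)$. They are injectively immersed, because every compact piece of a leaf is the image of a small embedded piece of another leaf under a power of $\tf$.

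In this section $Y$ is a Borel set with $f^{-1}(Y)=Y$ and $m(Y)>0$, and $\hY=\{\hx:x_0\in Y\}$. Entropies are computed with the normalized restriction $m_Y$ of $m$, or its lift, and $h(Y)$ is the entropy of $(f,m_Y)$. We need the following known facts.

\begin{theorem}\label{pesin}\
\begin{enumerate}
\item $h(Y)=\int(\chi^++\max\{\chi^-,0\})\,dm_Y$.
\item There is a measurable partition $\eta$ of $\hY$ such that $\hf^{-1}\eta$ refines $\eta$ and $H(\hf^{-1}\eta\mid\eta)=h(Y)$. For almost every $\hx$, the atom $\eta(\hx)$ is a neighborhood of $\hx$ in $W^u(\hx)$, and the conditional measure on it has a density with respect to volume which is the restriction of a positive continuous function on $W^u(\hx)$.
\item Almost every $x$ with $\chi^-(x)<0$ is an interior point of a compact $C^1$ arc $\sigma_x$, depending measurably on $x$ and tangent at $x$ to the Oseledets direction of $\chi^-$, along which forward orbits converge exponentially. Up to a null set, $\{\chi^-<0\}$ is a countable union of sets $\Omega$ such that
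\[
\int_\Omega\length(\sigma_x\cap S)\,dm(x)\le C_\Omega\, m(S)\quad\text{for every Borel set } S.
\]
\end{enumerate}
\end{theorem}

Item (1) is Pesin's formula, proved for endomorphisms by Liu \cite{Liu}; it passes from $m$ to $m_Y$ by Ruelle's inequality. Item (2) is the SRB property that follows from (1). Item (3) is the stable manifold theorem together with the Fubini form of absolute continuity: stable holonomies in a small piece of a Pesin block have Jacobians bounded above and below. For $C^2$ endomorphisms see \cite{QZ,QXZ,ACS}.

For $C^{1+\alpha}$ diffeomorphisms, (2) is contained in \cite{LS}, \cite[Theorem A and Corollary 6.1.4]{LY} and \cite{Brown}, and absolute continuity is in \cite{BP}. These results apply to $f$ through the usual realization of $\hT$ as an attractor (compare \cite{VY}), which we recall. Write $f=f_0\circ f_1$, with $f_0$ a $C^\infty$ covering and $f_1$ a diffeomorphism $C^1$ close to the identity. Let $D$ be the unit ball of $\R^4$ and $\iota:\TT\to\frac12D$ a smooth embedding, and regard $\TT\times D$ as a tubular neighborhood of a torus in $S^6$. For small $\delta$ and any smooth $R:\TT\to O(4)$, the map
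\[
(x,v)\mapsto(f_0(x),\iota(x)+\delta R(x)v)
\]
embeds $\TT\times D$ in its interior. All embeddings of $\TT$ in $S^6$ are isotopic, so by uniqueness of tubular neighborhoods this map extends to a diffeomorphism of $S^6$ for a suitable $R$. The map $f_1\times\mathrm{id}$ extends as well. The composition covers $f$ on $\TT\times D$ and contracts the fibers. Its attractor is $(\hT,\hf)$, its unstable manifolds are the sets $W^u(\hx)$, and its stable manifolds are locally products of those of $f$ with the fibers.

By backward contraction and Poincar\'e recurrence, the atom of $\hf^n\eta$ at a typical $\hx$ contains any given compact subset of $W^u(\hx)$ once $n$ is large. In particular, by (2), \emph{a null set meets almost every unstable manifold in a set of zero volume}. By (3), the same holds for the stable arcs.

The letter $P$ will denote a partition of $\TT$ into equal dyadic squares of diameter less than $1/(2L)$, and $P_i^j=\bigvee_{n=i}^j\hf^{-n}P$. The map $f$ is injective on each square. By induction, if $x,x'$ are in the same atom of $P_0^{n-1}$, then $\tf^j(s(x))$ and $\tf^j(s(x'))$ lie in the same lifted square for $0\le j<n$, and are at distance less than $1/2$ for $j=n$.

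We use two standard facts about $\Pi$ (see \cite{Rok}). First, as $P$ varies, the tails $\bigcap_nP_n^\infty$ generate $\Pi$, and so do the tails $\bigcap_nP_{-\infty}^{-n}$. Second, Pinsker's formula
\[
h(\hf,P\vee S)=h(\hf,S)+H(P\mid P_1^\infty\vee S_{-\infty}^\infty)
\]
holds for every finite partition $S$. By the first fact, $\Pi$ is contained in the $\sigma$-algebra $\cB$ of sets depending only on $x_0$. We fix a Borel function
\[
\beta:\TT\to[0,1]\quad\text{which generates }\Pi.
\]
Note that $\Pi$ contains every set which is invariant under an iterate of $\hf$.

\begin{lemma}\label{saturated}
For almost every $\hx$, we have $\beta=\beta(x_0)$ almost everywhere on the leaves of $\hx$ and, if $\chi^-(x_0)<0$, almost everywhere on $\sigma_{x_0}$.
\end{lemma}

\begin{proof}
By the Borel--Cantelli lemma, for almost every $\hx$ and every $P$, the distance from $x_n$ to the boundaries of the squares is at least $n^{-2}$ for large $|n|$. An orbit exponentially asymptotic to $\hx$, in the future or in the past, therefore has eventually the same itinerary in that direction. Since either kind of tail generates $\Pi$, the function $\beta$ is constant along stable arcs and unstable manifolds outside a null set. This set has zero volume in almost all of them.
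\end{proof}

The conditional probability of $x$ given $f(x)$ is $1/J(x)$. Hence, if $\chi^-=0$ almost everywhere on $Y$, Pesin's formula gives
\begin{equation}\label{folding}
H(P_0^{n-1}\mid\hf^{-n}\cB)=n\int\log J\,dm_Y=n\,h(Y).
\end{equation}
The following consequence is a case of the Rokhlin--Sinai theorem.

\begin{lemma}\label{tail}
If $\chi^-=0$ almost everywhere on $Y$, then every $\Gamma$-invariant measurable function on $\pi^{-1}(Y)$ is almost everywhere equal to a function of $\beta$.
\end{lemma}

\begin{proof}
Such a function descends to $Y$ and is measurable with respect to the $\hf$-invariant $\sigma$-algebra $\bigcap_n\hf^{-n}\cB$. Let $S$ be a finite partition of $Y$ into sets of this $\sigma$-algebra. Then $P_1^\infty\vee S_{-\infty}^\infty\subset\hf^{-1}\cB$. Pinsker's formula and \eqref{folding} give $h(Y)\ge h(\hf,S)+h(Y)$. So $S$ has zero entropy, and its elements belong to $\Pi$.
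\end{proof}

The next lemma says that a quantity which can be read both from the past and from the future carries little information.

\begin{lemma}\label{information}
Let $\kappa_n$ be measurable functions on $Y$, taking at most $C^n$ values. Suppose that, after discarding a null set, one of the following holds.
\begin{enumerate}
\item For every $P$, the number of values of $\kappa_n$ on an atom of $P_0^{n-1}$ is bounded independently of $n$. Moreover, there is a Borel function $u$, taking countably many values on almost every unstable manifold in $\hY$, such that $\kappa_n$ takes at most $Cn^2$ values on each level set of $u$.
\item We have $\chi^-=0$ on $Y$ and, for some $P$, the number of values of $\kappa_n$ on an atom of $P_{-n}^0$ is bounded independently of $n$.
\end{enumerate}
Then $H(\kappa_n)=o(n)$.
\end{lemma}

\begin{proof}
Write $I(S;\mathcal A)=H(S)-H(S\mid\mathcal A)$ for mutual information, and recall that
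\begin{equation}\label{mutual}
I(\kappa_n;\mathcal A)\le I(S;\mathcal A)+H(\kappa_n\mid S)
\end{equation}
for every finite partition $S$. Recall also that $H(P_0^{n-1})\le nh(Y)+o(n)$.

Assume (1), and put $\epsilon(P)=H(\hf^{-1}\eta\mid\eta\vee P_{-\infty}^0)$. As $P$ is refined, $P_{-\infty}^0$ increases to the full $\sigma$-algebra. Since $H(\hf^{-1}\eta\mid\eta)$ is finite, $\epsilon(P)$ tends to zero. By the chain rule,
\begin{align*}
nh(Y)=H(\hf^{-n}\eta\mid\eta)
&\le H(P_0^{n-1}\mid\eta)+\sum_{j=0}^{n-1}H(\hf^{-j-1}\eta\mid\hf^{-j}\eta\vee P_0^j)\\
&=H(P_0^{n-1}\mid\eta)+n\epsilon(P)+o(n).
\end{align*}
So $I(P_0^{n-1};\eta)\le n\epsilon(P)+o(n)$. As $P$ is arbitrary, \eqref{mutual} gives $I(\kappa_n;\eta)=o(n)$. It remains to see that $H(\kappa_n\mid\eta)=o(n)$. Given $\delta>0$ and a typical atom of $\eta$, finitely many level sets of $u$ carry all but $\delta$ of its measure. The entropy of $\kappa_n$ on that atom is therefore at most $O(\log n)+\delta n\log C$. Hence it is $o(n)$, and we conclude by dominated convergence.

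Assume (2). By \eqref{folding}, $H(P_{-n}^0\mid\cB)=nh(Y)$, so $I(P_{-n}^0;\cB)=o(n)$. Since $\kappa_n$ is $\cB$-measurable, \eqref{mutual} gives $H(\kappa_n)=I(\kappa_n;\cB)=o(n)$.
\end{proof}

We now bring in the expanding part of the semiconjugacy of Franks \cite{Fra}. The matrix $A$ acts on linear functionals by $\zeta\mapsto\zeta A$. Let $V\ne\{0\}$ be the invariant subspace corresponding to the eigenvalues of modulus greater than one. For $\zeta\in V$, the uniform limit $\psi_\zeta=\lim_n(\zeta A^{-n})\circ\tf^n$ exists, $\psi_\zeta-\zeta$ is continuous and $\ZZ$-periodic, and $\psi_\zeta\circ\tf=\psi_{\zeta A}$. It follows that
\begin{equation}\label{translation}
\psi_\zeta\circ g=\psi_\zeta+\zeta(A^{-n}k)\quad\text{for }g=\tf^{-n}T_k\tf^n\in\Gamma.
\end{equation}
Since $\psi_\zeta$ is linear in $\zeta$, these functions define a map $\Psi:\RR\to V^*$, which semiconjugates $\tf$ to a linear expansion. If $A$ is expanding, then $V^*=\RR$ and $\Psi$ is at bounded distance from the identity.

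For non-uniformly hyperbolic maps, it is noted in \cite{ACS} that area expansion makes unstable manifolds large. We need this for any sign of $\chi^-$.

\begin{lemma}\label{unbounded}
For almost every $\hx$, the map $\Psi$ is unbounded on the leaves of $\hx$. In particular, these leaves are unbounded.
\end{lemma}

\begin{proof}
In an adapted norm, $\hf$ multiplies the diameter of the $\Psi$-image of a leaf by at least a fixed factor greater than one. By Poincar\'e recurrence, this diameter is $0$ or $\infty$ almost everywhere. Suppose that it vanishes on a set of positive measure. This set is invariant, so it has the form $\hY$ up to a null set. Put
\[
u=\Psi\circ s,\qquad \kappa_n=\lfloor\tf^n\circ s\rfloor\in\ZZ.
\]
Then $u$ takes countably many values on almost every unstable manifold in $\hY$.

If $z,z'\in Q$ and $\Psi(z)=\Psi(z')$, then $\zeta(\tf^nz-\tf^nz')$ is bounded for each $\zeta\in V$. If $\dim V=1$, there is also a functional $\xi\notin V$ with $\xi A=\lambda\xi$ and $|\lambda|\le1$. As $\xi\circ\tf-\lambda\xi$ is bounded, $|\xi(\tf^nz-\tf^nz')|\le Cn$. In all cases $|\tf^nz-\tf^nz'|\le Cn$. Thus Lemma \ref{information}(1) applies, and $H(\kappa_n)=o(n)$.

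However, $\tf^n\circ s$ maps each level set of $\kappa_n$ injectively into a unit square, so the level sets have area at most $(\min J)^{-n}$. Therefore $H(\kappa_n)\ge n\log\min J+\log m(Y)$, a contradiction.
\end{proof}

\section{Invariant open sets}

For $b\in[0,1]$, let $O_b$ be the largest open subset of $\TT$ on which $\beta=b$ almost everywhere. These sets are pairwise disjoint, so $B=\{b:O_b\ne\emptyset\}$ is countable. Put
\[
O=\bigcup_{b\in B}O_b,\qquad E=\TT\setminus O.
\]

\begin{proposition}\label{atoms}
The sets $O_b$, $b\in B$, are permuted by $f^{-1}$ in finite cycles, and $O_b=\{\beta=b\}$ up to a null set. In particular $f^{-1}(E)=E$, and $\beta\notin B$ almost everywhere on $E$.
\end{proposition}

\begin{proof}
The level sets of $\beta$ of positive measure are the atoms of $\Pi$. The map $f^{-1}$ permutes them modulo null sets and preserves their measures, so all cycles are finite. If $f^{-1}\{\beta=b\}=\{\beta=b'\}$ modulo null sets, then $f^{-1}(O_b)=O_{b'}$, because $f$ is a local diffeomorphism. Hence $O_b$ is invariant under an iterate and belongs to $\Pi$. If it is non-empty, it must fill the atom which contains it.
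\end{proof}

Both theorems follow easily if $m(E)=0$, so our task is to understand $E$. We begin with two lemmas on curves in the plane.

\begin{definition}
A \emph{family} is a measurable collection of non-degenerate compact $C^1$ arcs $\gamma_\omega$ in a bounded part of $\RR$, indexed by a finite measure space $(\Omega,\nu)$, such that
\begin{equation}\label{family}
\int_\Omega\length(\gamma_\omega\cap S)\,d\nu(\omega)\le C\,m(S)\quad\text{for every Borel set }S\subset\RR,
\end{equation}
and such that $\beta$ is almost everywhere constant on each arc. This constant is the \emph{label} of the arc.
\end{definition}

By Theorem \ref{pesin}(3) and Lemma \ref{saturated}, the lifted stable arcs make up countably many families. Almost all one-dimensional leaves are also covered by countably many families, indexed by subsets of $(\hT,\hm)$. Indeed, fix an integer $r\ge1$ and $k\in\ZZ$. Take the arc of length $2r$ centered at $\hx$ in $W^u(\hx)$, and let $\gamma_{\hx}$ be its lift centered at $s(x_0)+k$. Let $\Omega_{n,j}$ be the set of $\hx$ for which the conditional measure of $\hf^n\eta$ at $\hx$ is at least $1/j$ times length on that arc. Integrating over $\Omega_{n,j}$ gives \eqref{family} with $C=j$. By Theorem \ref{pesin}(2), the sets $\Omega_{n,j}$ cover almost all of $\{\chi^-\le0\}$.

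\begin{lemma}\label{crossing}
Let $(\gamma_\omega)$ and $(\gamma'_{\omega'})$ be families. For $\nu\times\nu'$-almost every pair, if $\gamma_\omega$ meets $\gamma'_{\omega'}$, then the two arcs have the same label.
\end{lemma}

\begin{proof}
By symmetry and countable additivity, we may assume that all labels of the first family are less than some rational $q$ and that all labels of the second are greater than $q$. We must show that the set $M$ of intersecting pairs is null.

Let $S$ and $S'$ be the parts of a large disc where $\beta<q$ and $\beta>q$, respectively. The measure on the left of \eqref{family} is at most $Cm|_S$ for the first family and at most $Cm|_{S'}$ for the second. Let $\Delta_\epsilon=\{(z,z'):|z-z'|\le\epsilon\}$. If two arcs meet, then for small $\epsilon$ each has a subarc of length $\epsilon/2$ starting at a common point. The product of their length measures then gives $\Delta_\epsilon$ mass at least $\epsilon^2/4$. By Fatou's lemma,
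\begin{align*}
(\nu\times\nu')(M)&\le\liminf_{\epsilon\to0}\frac{4C^2}{\epsilon^2}\,(m\times m)\big(\Delta_\epsilon\cap(S\times S')\big)\\
&=\liminf_{\epsilon\to0}\frac{4C^2}{\epsilon^2}\int_{|w|\le\epsilon}m\big(S\cap(S'+w)\big)\,dw.
\end{align*}
The integrand is continuous in $w$ and vanishes at $w=0$. So the limit is zero.
\end{proof}

\begin{lemma}\label{jordan}
Suppose that, for two families, the set of intersecting pairs has positive measure. Then there is a positive measure set of quadruples $(\gamma_1,\gamma_2,\gamma_1',\gamma_2')$, with two arcs from each family, which have a common label and whose union contains a Jordan curve.
\end{lemma}

\begin{proof}
Two applications of the Cauchy--Schwarz inequality show that the quadruples with $\gamma_i\cap\gamma_j'\neq\emptyset$ for all $i,j$ have positive measure. By Lemma \ref{crossing}, almost all of them have a common label.

Applying \eqref{family} to a fixed arc shows that almost every arc of a family meets it in zero length. Applying \eqref{family} to shrinking discs shows that almost every arc misses a fixed point. So we may assume that any two of our four arcs meet in zero length, and that if two of them meet in a single point, then the other two miss that point.

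If two of the arcs have more than one common point, then one of them leaves the other and returns to it, which produces a Jordan curve. Otherwise the union is a finite graph. The four distinct points $\gamma_i\cap\gamma_j'$ are joined cyclically by subarcs with no common edges, so this graph contains a cycle.
\end{proof}

\emph{For the rest of this section and throughout the next, we assume that $m(E)>0$.} We say that a subset of $\RR$ is \emph{avoided} if, for almost every $\hy\in\hE$, no leaf of $\hy$ meets it.

\begin{lemma}\label{avoided}
For almost every $\hx\in\hE$, the leaves of $\hx$ are one-dimensional and avoided. If $\chi^-(x_0)<0$, the lifts of $\sigma_{x_0}$ are avoided too.
\end{lemma}

\begin{proof}
A typical two-dimensional leaf is an open set on which $\beta$ is almost everywhere constant, so it lies in $\pi^{-1}(O)$. Hence almost all leaves of points of $\hE$ are one-dimensional.

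If one of the other claims fails, Fubini's theorem provides two families, indexed by subsets of $\hE$ or $E$, to which Lemma \ref{jordan} applies. Almost every arc in these families has the following properties. Its label is not in $B$, by Proposition \ref{atoms}. It misses $\pi^{-1}(O)$, since otherwise it would meet the null set $\pi^{-1}(O)\cap\{\beta\notin B\}$ in positive length. Finally, by Lemma \ref{crossing}, $\beta(y_0)$ equals its label for almost every $\hy\in\hT$ having a one-dimensional leaf that meets it.

Choose four such arcs, with common label $b\notin B$, whose union contains a Jordan curve. Let $D$ be the open disc it bounds. For almost every $\hy$ with $y_0\in\pi(D)$, some leaf of $\hy$ meets $D$. This leaf is unbounded by Lemma \ref{unbounded}, so it meets one of the four arcs. It is then not contained in $\pi^{-1}(O)$, so it is one-dimensional, and $\beta(y_0)=b$. Thus $\beta=b$ almost everywhere on $\pi(D)$, contrary to $b\notin B$.
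\end{proof}

\begin{lemma}\label{sandwich}
For almost every $\hx\in\hE$, every avoided compact $C^1$ arc which meets a leaf $\ell$ of $\hx$ is a subarc of $\ell$.
\end{lemma}

\begin{proof}
Choose orientations measurably, and write the leaves of $\hx$ as $z+c_{\hx}$, where $\pi(z)=x_0$ and $c_{\hx}:\R\to\RR$ has unit speed and $c_{\hx}(0)=0$. Let $(\mathcal N_i)$ be a countable base for the topology of $C^1$ convergence on compact sets, and let $X_i=\{\hx\in\hE:c_{\hx}\in\mathcal N_i\}$. The projection of $\hm|_{X_i}$ to $\TT$ has a density $w_i$. For almost every $\hx$, the point $x_0$ is a Lebesgue density point of $\{w_i>0\}$ for every $i$ such that $\hx\in X_i$. Fix such an $\hx$ whose leaves are avoided.

Let $\sigma$ be an avoided arc meeting $\ell=z+c_{\hx}$ at the parameter $t_0$, and take $r>|t_0|+\length(\sigma)$. Choose $C^1$ tubular coordinates $(t,y)\in[-r,r]\times[-\delta,\delta]$ in which $z+c_{\hx}(t)$ is the point $(t,0)$. Given $0<\epsilon<\delta$, choose $\mathcal N_i\ni c_{\hx}$ so small that, for $\hy\in X_i$ and $z'$ near $z$, the curve $z'+c_{\hy}$ contains a graph over $[-r,r]$ which passes through $z'$ and lies in $\{|y|<\epsilon\}$.

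By the density property, for a positive measure set of $\hy\in X_i$ the point $y_0$ has such a lift $z'$ in $\{y>0\}$. For one of these $\hy$, the leaves miss both $\ell$ and $\sigma$. The corresponding graph lies in $\{0<y<\epsilon\}$ and misses $\sigma$. In the same way we find a graph in $\{-\epsilon<y<0\}$ which misses $\sigma$.

Starting from $(t_0,0)$ in either direction, $\sigma$ is confined between these graphs until it reaches $t=\pm r$. Since $\epsilon$ is arbitrary, it stays in $\{y=0\}$ until then. By the choice of $r$, it never gets that far.
\end{proof}

\begin{proposition}\label{lamination}
We have $\chi^-=0$ almost everywhere on $E$. There is an invariant set $X\subset\hE$ of full measure such that any two leaves of points of $X$ are disjoint or equal.
\end{proposition}

\begin{proof}
If $\chi^-(x_0)<0$ for a typical $\hx\in\hE$, then Lemmas \ref{avoided} and \ref{sandwich} show that a lift of $\sigma_{x_0}$ is a subarc of the leaf of $\hx$ through the same lift of $x_0$. This is impossible, as the two curves are transverse there. The second claim follows by applying the same lemmas to subarcs of leaves.
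\end{proof}

In particular, leaves in $E$ do not depend on the past. For almost every $z\in\pi^{-1}(E)$, almost all orbits with $x_0=\pi(z)$ belong to $X$, and they determine a single leaf $\ell(z)$ through $z$. Since $G$ is countable, $\ell(z)$ is defined on a $G$-invariant Borel set $Z$ of full measure in $\pi^{-1}(E)$, and
\begin{equation}\label{equivariant}
\ell(gz)=g\,\ell(z)\quad\text{for all }g\in G,\ z\in Z.
\end{equation}
For almost every $z\in Z$, almost every point $z'$ of $\ell(z)$ belongs to $Z$, and then $\ell(z')=\ell(z)$. Since $E$ is closed, such a leaf lies in $\pi^{-1}(E)$. From now on a \emph{leaf} is one of the curves $\ell(z)$, $z\in Z$. Whenever a geometric property has been proved for almost every leaf, we remove a $G$-invariant null set from $Z$ so that it holds for all of them.

\section{Two auxiliary lemmas}

By \eqref{translation} and \eqref{equivariant}, the shape of $\Psi(\ell(z))$, as seen from $\Psi(z)$, is a $\Gamma$-invariant function of $z$. By Lemma \ref{tail}, a leaf must therefore look the same from almost all of its points. This forces it to be straight.

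\begin{lemma}\label{straight}
Almost every leaf is mapped by $\Psi$ monotonically onto a full straight line in $V^*$.
\end{lemma}

\begin{proof}
By Proposition \ref{lamination} and Lemmas \ref{saturated} and \ref{tail}, a $\Gamma$-invariant measurable function on $Z$ is almost everywhere constant on almost every leaf. We apply this twice, for each $\zeta$ in a countable dense subset of $V$ which is symmetric about the origin.

Given a continuous $p:\R\to\R$ and $r>0$, call $t$ an \emph{$r$-peak} of $p$ if there are $a<t<b$ with
\[
p(a),\,p(b)<p(t)-2r\qquad\text{and}\qquad p<p(t)+r\ \text{ on }[a,b].
\]
The set of $r$-peaks is open, and we claim that it is never dense. Let $t$ be an $r$-peak, let $t'$ be the first point after $t$ with $p(t')=p(t)-3r/2$, and let $t''$ be close to $t'$. Going left from $t''$ to $t$, the function rises by more than $r$ before it can fall by $2r$. So $t''$ is not an $r$-peak, which proves the claim.

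The set of $z\in Z$ which are $r$-peaks of $\psi_\zeta$ along $\ell(z)$ is measurable and $\Gamma$-invariant. On almost every leaf it has zero or full measure, so by the claim there are no $r$-peaks at all. But if $p$ is not monotone, then $p$ or $-p$ has an $r$-peak for some rational $r$. Hence, on almost every leaf $\ell$, the function $\psi_\zeta$ is monotone for a dense set of $\zeta$, and so for all $\zeta\in V$. If the images of three points of $\ell$ were not collinear, some $\psi_\zeta$ would be strictly larger at the middle point than at the other two. So $\Psi$ maps $\ell$ monotonically into a line.

Next, $z\mapsto\sup_{\ell(z)}\psi_\zeta-\psi_\zeta(z)\in[0,\infty]$ is $\Gamma$-invariant. Hence, on almost every leaf, $\psi_\zeta$ is either constant or unbounded above, and the same is true of $-\psi_\zeta$. Since $\Psi$ is not constant on the leaf by Lemma \ref{unbounded}, the image is the whole line.
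\end{proof}

Suppose that $\dim V=1$. Then $A$ has real eigenvalues with $|\lambda|\le1<|\mu|$. We take functionals with $\zeta A=\mu\zeta$ and $\xi A=\lambda\xi$ as horizontal and vertical coordinates on $\RR$. By Lemma \ref{straight}, each leaf is a properly embedded line along which $\zeta$ goes from $-\infty$ to $+\infty$. It separates the plane into an upper and a lower side, containing respectively the upper and lower end of each vertical line. Distinct leaves are disjoint, so they are totally ordered: $\ell<\ell'$ if $\ell'$ lies on the upper side of $\ell$. This order is preserved by $\Gamma$, and $\tf$ preserves or reverses it according to the sign of $\lambda$. Since $\Gamma$ is abelian, for $g\in\Gamma$, $k\in\ZZ$ and $j\ge1$ we get
\begin{equation}\label{order}
g\ell\le\ell+k\implies g^j\ell\le\ell+jk,
\end{equation}
and likewise with the inequalities reversed.

The second lemma is where the hypothesis on the eigenvalues enters. It plays the role of the count of sheets in \cite{And16}. Here $V$ may have either dimension.

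\begin{lemma}\label{spread}
Suppose that $\pm1$ are not eigenvalues of $A$. Let $\xi\ne0$ be a functional with $\xi A=\lambda\xi$, and let $\varphi:Z\to\R$ be a Borel function such that
\begin{equation}\label{phi}
\varphi\circ\tf=\lambda\varphi,\qquad\varphi\circ T_k=\varphi+\xi(k)\quad(k\in\ZZ).
\end{equation}
Then there is $\theta>0$ such that, with respect to $m_E$,
\[
H(\lfloor t\,\varphi\circ s\rfloor)\ge\theta\log t-C\quad\text{for all }t\ge1.
\]
\end{lemma}

\begin{proof}
For all $k,k'$ we have $|\det(k,k')|\le C(|k||\xi(k')|+|k'||\xi(k)|)$, and determinants of integer vectors are integers. So there is $c>0$ with the following property: if $R\rho<c$, then the elements of
\[
K(R,\rho)=\{k\in\ZZ:|k|\le R,\ |\xi(k)|\le\rho\}
\]
are collinear with one another and with their images under $A$. Such a set cannot meet every coset of $A\ZZ$ in $\ZZ$. Otherwise, as $d\ge2$, there would be a primitive eigenvector $v\in\ZZ$ with $\Z v+A\ZZ=\ZZ$. Then $A$ would act surjectively on $\ZZ/\Z v\cong\Z$, and would have an eigenvalue $\pm1$.

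Let $I$ be an interval of length $1/t$, let $S=\{z\in Z\cap Q:\varphi(z)\in I\}$, and put $S_j=\pi(\tf^jS)$. Suppose that all $d$ preimages of some point belong to $S_j$, and choose lifts $z_1,\dots,z_d\in\tf^jS$ of them. The integer vectors $\tf z_i-\tf z_1$ represent all cosets of $A\ZZ$. By \eqref{phi}, they belong to $K(2L^{j+1},L^{j+1}/t)$. This is impossible if $2L^{2j+2}<ct$.

For such $j$, every point of $S_{j+1}=f(S_j)$ has a preimage outside $S_j$. Therefore
\[
m(S_j)=\int_{S_{j+1}}\sum_{y\in f^{-1}(x)\cap S_j}\frac1{J(y)}\,dm(x)\le\Big(1-\frac1{\max J}\Big)m(S_{j+1}).
\]
Iterating gives $m(S)\le Ct^{-\theta}$ for some $\theta>0$. This bounds the measure of every level set of $\lfloor t\,\varphi\circ s\rfloor$, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

Assume that $\pm1$ are not eigenvalues of $A$. We first prove that $m(E)=0$. Suppose instead that $m(E)>0$.

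\subsection*{The expanding case}
Suppose that $\dim V=2$. By Lemma \ref{straight}, each leaf stays at bounded distance from a straight line and runs from one end of it to the other. If two of these lines were not parallel, the two leaves would join the two pairs of opposite sides of a large parallelogram, and would meet. Since distinct leaves are disjoint, all the lines are parallel. Their direction is $A$-invariant, because $\Psi\circ\tf=A\Psi$.

Let $\xi\neq0$ vanish on this direction. Then $\xi A=\lambda\xi$ with $|\lambda|>1$. The function $\varphi=\psi_\xi$ satisfies \eqref{phi} and is constant on each leaf, so $u=\varphi\circ s$ takes countably many values on almost every unstable manifold in $\hE$. Put $\kappa_n=\lfloor|\lambda|^nu\rfloor$. Since $\lambda^nu=\varphi\circ\tf^n\circ s$ and $\varphi-\xi$ is bounded, $\kappa_n$ takes boundedly many values on each atom of $P_0^{n-1}$. Lemma \ref{information}(1) gives $H(\kappa_n)=o(n)$, which contradicts Lemma \ref{spread}.

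\subsection*{The hyperbolic case}
Suppose that $\dim V=1$, so that $\xi A=\lambda\xi$ with $0<|\lambda|<1$. Then $\lambda$ is irrational and $\xi(\ZZ)$ is dense in $\R$. The function $\xi\circ\tf-\lambda\xi$ is bounded, which has two consequences. First, the oscillation of $\xi$ on a leaf is at most a uniform constant $C_0$, since for large $n$ any compact subarc is the image under $\tf^n$ of an arc of length less than one. Second, the limit
\[
\varphi=\lim_{n\to\infty}\lambda^n\,\xi\circ\tf^{-n}
\]
exists on $\RR$, is at bounded distance from $\xi$, and satisfies $\varphi\circ\tf=\lambda\varphi$.

We claim that $\varphi$ also satisfies the second identity in \eqref{phi} on $Z$. This is a measurable counterpart of \cite[Theorem A]{GX}. Let $z\in Z$, $\ell=\ell(z)$ and $g=\tf^{-n}T_k\tf^n$, and put $\Delta=\xi(gz)-\xi(z)$. Choose $k'\in\ZZ$ with
\[
\Delta+2C_0<\xi(k')<\Delta+2C_0+1.
\]
Then $g\ell<\ell+k'$. By \eqref{order}, $\xi(g^jz)\le\xi(z)+j\xi(k')+2C_0$ for all $j\ge1$. On the other hand, $g^jz=\tf^{-n}(\tf^nz+jk)$ stays at bounded distance from $z+jA^{-n}k$ as $j\to\infty$. Hence $\lambda^{-n}\xi(k)\le\xi(k')$. Together with the symmetric argument, this gives
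\[
|\xi(gz)-\xi(z)-\lambda^{-n}\xi(k)|\le2C_0+1.
\]
Apply this at the point $\tf^{-n}z$, multiply by $|\lambda|^n$ and let $n\to\infty$. We obtain $\varphi(z+k)=\varphi(z)+\xi(k)$, as claimed.

Let $\hx,\hx'$ be orbits in $\pi(Z)$ which belong to the same atom of $P_{-n}^0$, and put $w=s(x_{-n})$ and $w'=s(x'_{-n})$. Then $\tf^nw=s(x_0)+k$ and $\tf^nw'=s(x_0')+k$ with the same $k\in\ZZ$. Consequently
\[
|\varphi(s(x_0))-\varphi(s(x_0'))|=|\lambda|^n|\varphi(w)-\varphi(w')|\le C|\lambda|^n.
\]
So Lemma \ref{information}(2) applies to $\kappa_n=\lfloor|\lambda|^{-n}\varphi\circ s\rfloor$ and gives $H(\kappa_n)=o(n)$. Again this contradicts Lemma \ref{spread}.

\subsection*{Conclusion}
We have shown that $O$ has full measure. By Proposition \ref{atoms}, any two sets $O_b$ and $O_{b'}$ are invariant under a common iterate $f^p$. The matrix $A^p$ has no eigenvalue of modulus one, so $f^p$ is transitive by Theorem \ref{andersson}. Hence $B$ has only one element, and $\beta$ is constant almost everywhere. \qed

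\section{Proof of Theorem \ref{second}}

Since $m$ has full support, ergodicity implies transitivity and the K-property implies topological mixing. We prove the converses.

Suppose first that $m(E)=0$. If $f$ is transitive, the sets $O_b$ form a single cycle. Every invariant set is a union of these sets modulo null sets, so $f$ is ergodic. If $f$ is topologically mixing, the cycle has length one and $\Pi$ is trivial.

Now suppose that $m(E)>0$. We shall show that $f$ is not topologically mixing, and that it is either ergodic or not transitive. By Section \ref{proofmain}, the eigenvalues of $A$ are $\lambda=\pm1$ and $\mu=\pm d$. Normalize $\xi$ so that $\xi(\ZZ)=\Z$. Let $v$ generate $\ZZ\cap\ker\xi$, normalize $\zeta$ so that $\zeta(v)=1$, and take $w\in\ZZ\cap\ker\zeta$ with $\xi(w)>0$. Then $Av=\mu v$ and $Aw=\lambda w$. Since $A$ acts bijectively on $\ZZ/\Z v$, the map $\tf$ induces an area preserving covering of the annulus $\mathbb A=\RR/\Z v$.

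\begin{lemma}\label{closed}
Almost every leaf satisfies $\ell+v=\ell$.
\end{lemma}

\begin{proof}
We first show that almost every leaf satisfies
\begin{equation}\label{band}
\ell-w<\ell+Nv<\ell+w\quad\text{for all }N\in\Z.
\end{equation}
The periodic sets $Z_{N,M}=\{z\in Z:\ell(z)+Nv\ge\ell(z)+Mw\}$ decrease to the empty set as $M\to\infty$. Let $z\in Z_{N,1}$, $\ell'=\tf^{-2n}\ell(z)$ and $g=\tf^{-2n}T_{Nv}\tf^{2n}$. Then $g\ell'\ge\ell'+w$ and $g^{d^{2n}}=T_{Nv}$. By \eqref{order}, $\tf^{-2n}(Z_{N,1})\subset Z_{N,d^{2n}}$. As $f$ preserves $m$ and $n$ is arbitrary, $Z_{N,1}$ is null. This proves the second inequality in \eqref{band}, and the first follows on replacing $N$ by $-N$.

The sequence $(\ell+jv)_{j\in\Z}$ is either constant or strictly monotone. Hence $Z'=\{z\in Z:\ell(z)+v\ne\ell(z)\}$ is $G$-invariant. Suppose that it has positive measure. For $z\in Z'$, let $\Sigma(z)$ be the union over $j\geq1$ of the regions between $\ell(z)-jv$ and $\ell(z)+jv$. This is a $T_v$-invariant neighborhood of $z$. By \eqref{band}, its translates by multiples of $2w$ are disjoint, so its image in $\mathbb A$ has area at most $2\xi(w)$.

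For $z'\in\Sigma(z)\cap Z'$, let $j$ be the integer such that $\ell(z')$ either equals $\ell(z)+jv$ or lies strictly between $\ell(z)+jv$ and $\ell(z)+(j+1)v$. Put
\[
D(z,z')=\psi_\zeta(z')-\psi_\zeta(z)-j.
\]
The integer associated with $(\tf z,\tf z')$ differs from $\mu j$ by at most $d$, so
\begin{equation}\label{drift}
|D(\tf z,\tf z')-\mu D(z,z')|\le d.
\end{equation}
The function $D$ is unchanged if $v$ is added to either variable, or if the same integer vector is added to both. It thus descends to a subset of the quotient of $\mathbb A\times\mathbb A$ by simultaneous deck transformations. This subset has finite measure, and is mapped into itself by the measure preserving map induced by $\tf\times\tf$. By \eqref{drift}, $|D|$ tends to infinity along every orbit that starts with $|D|>2$. Poincar\'e recurrence gives $|D|\le2$ almost everywhere.

Choose a density point $z$ of $Z'$ such that $|D(z,\cdot)|\le2$ almost everywhere on $\Sigma(z)\cap Z'$. This set has positive measure, and the bound holds almost everywhere along the leaf of almost each of its points. But along such a leaf $j$ is constant and $\psi_\zeta$ is continuous and unbounded, a contradiction.
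\end{proof}

Thus the leaves project to disjoint essential simple closed curves in $\mathbb A$. Let $a(\ell)$ be the signed area in $\mathbb A$ between $\{\xi=0\}$ and $\ell$. The function $a$ is strictly increasing, and $a(\ell+k)=a(\ell)+\xi(k)$. So $a(\ell)\bmod1$ determines the curve $\pi(\ell)$. Since each leaf has zero area, $a$ takes uncountably many values. The annulus between two leaves is the full preimage in $\mathbb A$ of the annulus between their images, so these annuli have the same area. It follows that
\[
a(\tf\ell)=\lambda a(\ell)+c
\]
for some constant $c$. Let $\rho(t)=\lambda t+c$ be the corresponding isometry of $\R/\Z$.

Consider an open arc $I$ of $\R/\Z$ whose endpoints are values of $a$. There are arbitrarily short such arcs. The region between the corresponding leaves projects to an open annulus $U(I)\subset\TT$, of area $|I|$ and with null boundary. Disjoint arcs give disjoint annuli, and $f(U(I))=U(\rho I)$.

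If $\rho$ has finite order and $I$ is short, then $\bigcup_{n\ge0}U(\rho^nI)$ is a forward invariant open set which is not dense. So $f$ is neither transitive nor topologically mixing.

Otherwise $\rho$ is an irrational rotation. For short $I$ we have $\rho^nI\cap I=\emptyset$ for infinitely many $n$, so $f$ is not topologically mixing. The values of $a$ are dense. An open disc missing the projections of all leaves would therefore lie in annuli $U(I)$ of arbitrarily small area, which is absurd. As the leaves project into $E$, this shows that $E=\TT$. An invariant measurable function is almost everywhere constant on almost every leaf, so it is almost everywhere equal to a function of $a\bmod1$. The distribution of $a\bmod1$ is $\rho$-invariant, hence is Lebesgue measure, for which $\rho$ is ergodic. So the function is constant, and $f$ is ergodic. \qed

\end{document}
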